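\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\bM}{\mathbf M}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Horizon Instability for the Massive Klein--Gordon Equation on Extremal Black Holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

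\begin{abstract}
\noindent
We find the late-time asymptotics of the transversal derivatives of a Klein--Gordon field of arbitrary mass $m>0$ on a degenerate event horizon. For generic data, each derivative of order $k>h$ grows exactly as $v^{k-h}$, where $h>1$ is determined by the mass and the near-horizon geometry. This extends the Aretakis instability to all masses, as predicted by Lucietti, Murata, Reall and Tanahashi. The result covers the extremal Reissner--Nordstr\"om and Majumdar--Papapetrou spacetimes, and axisymmetric fields on extremal Kerr--Newman. The proof needs no spatial symmetry, no conservation law on the horizon, and no local energy decay.
\end{abstract}

\section{Introduction}

We study the solutions of the Klein--Gordon equation
\begin{equation}\label{KG}
\Box_g\phi=m^2\phi,\qquad m>0,
\end{equation}
on the event horizon of a stationary extremal black hole. The exterior region is $\R\times X$, with time variable $v\in\R$. Here $X$ is a connected manifold of dimension at least two with a nonempty compact boundary $S$, which may be disconnected. The future horizon is $\R\times S$. After multiplication by a positive function, \eqref{KG} takes the form
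\begin{equation}\label{L}
\cL\phi:=c\,\ddot\phi-\cB\dot\phi+P\phi=0,
\end{equation}
where the dot stands for $\pa_v$ and
\[
\cB=2B+\dv B,\qquad Pu=-\dv(G\,du)+Uu .
\]
The functions $c,U$, the vector field $B$ and the symmetric contravariant tensor $G$ are real, smooth on $X$ up to the boundary, and independent of $v$. The divergence refers to a smooth positive density $d\mu$.

We fix a collar $[0,1]\times S$ with coordinates $(\rho,y)$ and put $D=\rho\pa_\rho$. A \emph{b-field} is a combination of $D$ and of vector fields on $S$ with coefficients smooth in the collar. A \emph{b-operator} is a finite sum of products of b-fields and smooth functions. We impose three conditions.

\medskip\noindent
{\bf C1.} $c>0$ and $U>0$ on $X$, and $G$ is positive definite on $X\setminus S$.

\smallskip\noindent
{\bf C2.} In the collar $d\mu=d\rho\,dy$, the difference $B-\pa_\rho$ is a b-field, and
\[
G=D\otimes D+G_S+\rho\,G_1 .
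\]
Here $G_S$ is a positive definite tensor on $S$, and $G_1$ is a sum of symmetric products of b-fields.

\smallskip\noindent
{\bf C3.} $c+G^{-1}(B,B)\le CU$ outside a compact subset of $X$. Moreover, for the Lorentzian metric with inverse $-c\,\pa_v^2+2B\,\pa_v+G$, the causal future of any compact set has relatively compact intersection with $\{v\le T\}$ for every $T$.
\medskip

Condition C1 means that the slices $v=\mathrm{const}$ are spacelike, the mass is positive, and there is no ergoregion. Condition C2 means that the horizon is degenerate, with an $AdS_2$ throat. Condition C3 holds for asymptotically flat ends. We check them for the standard black holes in Section \ref{app}.

We consider real initial data $\phi(0),\dot\phi(0)\in C_0^\infty(X)$, which need not vanish on $S$. The horizon is a characteristic outflow boundary, so no boundary condition is imposed. By the standard theory of the Cauchy problem there is a unique smooth solution for $v\ge0$, and its support is compact on bounded time intervals. We write
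\[
\gamma_k w=\pa_\rho^kw|_{\rho=0}.
\]

\begin{defin}\label{defh}
Let $A=-\dv_S(G_S\,d\,\cdot)+U|_S$, a positive elliptic operator in $L^2(S,dy)$. Its two lowest distinct eigenvalues are written as $h(h-1)$ and $h'(h'-1)$ with $1<h<h'$. The lowest eigenspace is denoted by $\bM$.
\end{defin}

We prove that for every integer $k>h$,
\begin{equation}\label{main0}
\gamma_k\phi(v)=\Big(-\frac12\Big)^k\frac{\Gamma(h+k)}{\Gamma(h)}\,I[\phi]\,v^{k-h}+O(v^{k-h-\delta/2}),\qquad v\to\infty,
\end{equation}
uniformly on $S$, with some $\delta>0$. The coefficient $I[\phi]\in\bM$ is found from the initial data by solving one elliptic equation, and it is nonzero for generic data. The derivatives of order $k<h$ tend to zero as distributions on $S$. For the extremal Reissner--Nordstr\"om black hole of mass $M$,
\[
h=\tfrac12+\sqrt{\tfrac14+m^2M^2}.
\]
So a mass raises the order of the first growing derivative, but no value of the mass removes the instability.

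We recall what was known. The instability of extremal horizons was discovered for $m=0$ by Aretakis \cite{A11}, who derived it on the Reissner--Nordstr\"om background from conservation laws along the horizon and from decay estimates. The conservation laws were extended to general extremal horizons by Aretakis \cite{A15} and by Lucietti and Reall \cite{LR}. Precise asymptotics for $m=0$ on extremal Reissner--Nordstr\"om are due to Angelopoulos, Aretakis and Gajic \cite{AAG}. Fang, Giorgi and Wan \cite{FGW} proved decay and instability for $m=0$ on strongly charged extremal Kerr--Newman black holes.

Horizon instabilities without conservation laws were established by Gajic for azimuthal modes on extremal Kerr \cite{G23} and for charged fields on Reissner--Nordstr\"om \cite{G26}, in both cases for massless fields. A result of this type on the extremal Reissner--Nordstr\"om--de Sitter background appears in \cite{dS}. These works concern explicit symmetric metrics, and they obtain the growth rates from sharp decay estimates.

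Equation \eqref{KG} on extremal Reissner--Nordstr\"om was considered by Lucietti, Murata, Reall and Tanahashi \cite{LMRT}. For the discrete masses $m^2M^2=n(n+1)$, $n\in\N$, they found conservation laws and deduced an instability. On numerical grounds they predicted that for \emph{every} mass some transversal derivative generically blows up. Gralla and Zimmerman \cite{GZ} derived the rates $v^{k-h}$ formally, by matched asymptotic expansions, and argued that they are universal; see also \cite{KaK}. As far as we know, the prediction of \cite{LMRT} has remained open, and these rates were not proved for any $m>0$ on an asymptotically flat black hole.

Two features separate the massive problem from the massless one. Up to lower order terms, \eqref{L} implies
\[
2\,\pa_v\gamma_{k+1}\phi=\big(A-k(k+1)\big)\gamma_k\phi .
\]
i) This gives a conservation law only when $k(k+1)$ is an eigenvalue of $A$, which fails for most masses.\\
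ii) One could try to prove $\gamma_0\phi\sim v^{-h}$ and then integrate. However, massive fields are expected to have an oscillating tail of size $v^{-5/6}$, much larger than $v^{-h}$, and they are stably trapped far from the black hole. For such tails on subextremal spherically symmetric backgrounds see \cite{PSV,SV}. For several black holes we know of no polynomial decay estimate.

We avoid decay estimates in the exterior altogether. Integration in $v$ amplifies only the frequencies near zero, and all other frequencies are controlled by the finiteness of the energy flux through the horizon. The proof has three parts.

I. We subtract from $\phi$ a self-similar solution of the near-horizon equation, known from \cite{LMRT,GZ}. Its coefficient is chosen to cancel the leading singularity of the time integral of $\phi$ at $\rho=0$. This way of fixing a tail is due to Gajic \cite{G22}, who developed the use of time integrals in works such as \cite{AAG}.

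II. We average the difference over time intervals of length $1/\ve$, and approximate the average by a finite Born series in $P^{-1}(\cB\pa_v-c\,\pa_v^2)$. Each iteration gains a factor $\ve$ and loses a power of $\rho$, so we regularize each term in the layer $\rho\le\ve$. The remainder is bounded by the energy identity. For related low energy expansions see \cite{JK,H}. Finite Born series whose terms and remainder are estimated by different methods were used for the Klein--Gordon equation in \cite{KK}.

III. The resulting flux bounds control the Fourier transforms of the horizon traces near zero frequency. This gives \eqref{main0} in a negative Sobolev norm on $S$. Uniform convergence follows by interpolation.

Section \ref{model} treats the near-horizon equation. In Section \ref{full} we construct $I[\phi]$ and prove \eqref{main0}. Section \ref{app} contains the applications. Appendix A gives a rough bound for tangential derivatives, and Appendix B gives a lemma on Fourier integrals.

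\section{Near-horizon Klein--Gordon equation}\label{model}

By C2, in the collar we have
\begin{equation}\label{pert}
P=P_0+\rho P_1,\qquad \cB=2\pa_\rho+\cB_1,\qquad P_0=-\pa_\rho\rho^2\pa_\rho+A,
\end{equation}
where $P_1$ and $\cB_1$ are b-operators of orders two and one. The near-horizon operator is $\cL_0=-2\pa_v\pa_\rho+P_0$.

We fix two smooth cutoffs. The first is $\zeta=\zeta(\rho)\in C_0^\infty[0,1)$, with $\zeta=1$ on $[0,1/2]$, extended by zero outside the collar. The second is $\theta=\theta(v)$, with $\theta=0$ for $v\le1$ and $\theta=1$ for $v\ge2$.

\subsection{Self-similar solution}

Put
\[
W(v,\rho)=v^{-h}\Big(1+\frac{v\rho}2\Big)^{-h}
\]
and
\begin{equation}\label{e}
e(\rho)=\frac{2^{1-h}\Gamma(2h-1)}{\Gamma(h)}\,\rho^{h-1}\times
\begin{cases}\Gamma(1-h),&h\notin\N,\\[2pt] (-1)^h\log\rho\,/\,\Gamma(h),&h\in\N.\end{cases}
\end{equation}

\begin{lemma}\label{lW}
i) $\cL_0(WY)=0$ for $Y\in\bM$.\\
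ii) For all $i,k,l\ge0$,
\begin{equation}\label{Wb}
|\pa_v^i\pa_\rho^kD^lW|\le Cv^{k-h-i}(1+v\rho)^{-h-k},\qquad v>0,\quad\rho\ge0 .
\end{equation}
iii) The function $\int\theta(v)W(v,\rho)\,dv-e(\rho)$ is smooth on $[0,1]$.
\end{lemma}

\begin{proof}
Write $W=v^{-h}f(x)$ with $x=v\rho/2$ and $f=(1+x)^{-h}$. Then
\[
(2\pa_v\pa_\rho+\pa_\rho\rho^2\pa_\rho)W=v^{-h}\big[x(1+x)f''+(1-h+2x)f'\big]=h(h-1)W,
\]
which is i). The operators $D$ and $v\pa_v$ preserve the class of functions $v^{-h}f(x)$ such that $|f^{(k)}(x)|\le C_k(1+x)^{-h-k}$ for all $k$. This gives ii).

For iii), let $N=\lceil h\rceil$. The $N$-th derivative of the integral equals
\[
\Big(-\frac12\Big)^N\frac{\Gamma(h+N)}{\Gamma(h)}\int_0^\infty\theta(v)\,v^{N-h}\Big(1+\frac{v\rho}2\Big)^{-h-N}dv .
\]
Replacing $\theta$ by $1$ changes this by a smooth function of $\rho\ge0$. After the replacement we have a beta integral, and the expression becomes
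\[
(-1)^N\,\frac{2^{1-h}\Gamma(2h-1)\Gamma(N+1-h)}{\Gamma(h)}\,\rho^{h-1-N}=e^{(N)}(\rho).\qedhere
\]
\end{proof}

\subsection{Stationary problem}

\begin{defin}
$\cA^\beta$ is the space of $u\in C^\infty(X\setminus S)$ such that $|Qu|\le C_Q\rho^\beta$ in the collar for every b-operator $Q$.

$\cC^\beta$ is the space of $u\in C^\infty(X\setminus S)$ such that
\[
|\pa_\rho^kQu|\le C_{k,Q}(1+\rho^{\beta-k})
\]
in the collar for every $k\ge0$ and every differential operator $Q$ on $S$.
\end{defin}

Both are Fr\'echet spaces, with the best constants and the seminorms of $C^\infty(X\setminus S)$ as seminorms. The operator $P$ preserves them, and $\cB$ maps $\cC^\beta$ to $\cC^{\beta-1}$. Let $\beta>-1$ be noninteger. Then each $u\in\cC^\beta$ has a Taylor polynomial $\pi_\beta u$ in $\rho$ of degree less than $\beta$, with coefficients in $C^\infty(S)$; for $\beta<0$ it is zero. By Taylor's formula, $u\mapsto u-\zeta\pi_\beta u$ is continuous from $\cC^\beta$ to $\cA^\beta$.

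In the variable $z=-\log\rho$, the operators $P$ and $P_0$ are uniformly elliptic on a half-cylinder, and their coefficients are bounded with all derivatives. By \emph{interior estimates} we mean the usual elliptic estimates on pieces of this cylinder of unit length.

\begin{lemma}\label{lP0}
Let $-1/2<\beta<h'-1$ and $\beta\ne h-1$. Suppose that $u\in\cA^{-1/2}$ and $P_0(\zeta u)\in\cA^\beta$. Then $u-\zeta\rho^{h-1}Y\in\cA^\beta$ for some $Y\in\bM$. In particular, $u\in\cA^\beta$ if $\beta<h-1$.
\end{lemma}

\begin{proof}
Expand $\zeta u$ and $f=P_0(\zeta u)$ in the eigenfunctions of $A$, and write the eigenvalues as $\nu_j^2-1/4$ with $\nu_j>0$. The coefficients satisfy
\[
-(\rho^2u_j')'+(\nu_j^2-\tfrac14)u_j=f_j,\qquad |f_j(\rho)|\le C_N\nu_j^{-N}\rho^\beta\quad\text{for all }N .
\]
The homogeneous solutions are $\rho^{-1/2\pm\nu_j}$, and $u_j=O(\rho^{-1/2})$ on $(0,\infty)$. Hence
\[
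u_j(\rho)=\frac1{2\nu_j}\int_0^1(\rho s)^{-1/2}\min\Big(\frac\rho s,\frac s\rho\Big)^{\nu_j}f_j(s)\,ds .
\]
If $\nu_j>\beta+1/2$, this is $O(\nu_j^{-N}\rho^\beta)$. The only other case is $\nu_j=h-1/2$ with $\beta>h-1$, and then
\[
u_j(\rho)=\frac{\rho^{h-1}}{2h-1}\int_0^1s^{-h}f_j(s)\,ds+O(\rho^\beta).
\]
Summing over $j$ gives the required bound in $L^2(S)$. The bounds for all b-derivatives follow from interior estimates.
\end{proof}

\section{Full Klein--Gordon equation}\label{full}

From now on we fix
\begin{equation}\label{alpha}
\alpha=h-1+\delta,\qquad 0<\delta<\min(1/2,\,h'-h),
\end{equation}
with $\delta$ so small that $(h-1,\alpha]$ contains no point of $\frac12\mathbb Z$.

\subsection{Stationary problem}

Let $\cE$ be the completion of $C_0^\infty(X)$ in the norm
\[
\|u\|_\cE^2=\int_X\big(G(du,du)+Uu^2\big)\,d\mu .
\]
For $u\in C_0^\infty(X)$ we have $\|\zeta(\rho/\ve)u\|_\cE=O(\ve^{1/2})$, so $C_0^\infty(X\setminus S)$ is dense in $\cE$. Thus the dual $\cE^*$ is a space of distributions on $X\setminus S$, and $P:\cE\to\cE^*$ is an isomorphism. We have $\zeta\,\cC^\beta\subset\cE$ for $\beta>-1/2$, and $L^2$ functions with a fixed compact support embed continuously in $\cE^*$.

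For $w\in C_0^\infty(X\setminus S)$,
\[
\langle\cB u,w\rangle=\int(w\,Bu-u\,Bw)\,d\mu,\qquad |Bu|^2\le G^{-1}(B,B)\,G(du,du).
\]
Hence C3 implies that
\begin{equation}\label{far}
c\ \text{ and }\ (1-\zeta)\cB\ \text{ are bounded from }\cE\text{ to }\cE^* .
\end{equation}
Put $\cU^\beta=\cC^\beta\cap\cE$ and $\cF^\beta=\cC^\beta\cap\cE^*$. By \eqref{far},
\begin{equation}\label{loss}
c,\ \cB:\ \cU^{\beta+1}\to\cF^{\beta}\quad\text{are continuous for }\beta>-1/2 .
\end{equation}

\begin{lemma}\label{lP}
i) If $-1/2<\beta<h-1$ and $\beta$ is noninteger, then $P^{-1}:\cF^\beta\to\cU^\beta$ is continuous.\\
ii) For $f\in\cF^\alpha$ there is a unique $\cQ f\in\bM$ such that
\begin{equation}\label{Q}
P^{-1}f-\zeta e\,\cQ f\in\cU^\alpha .
\end{equation}
Both $\cQ f$ and the function \eqref{Q} depend linearly and continuously on $f$.\\
iii) If in ii) $h\notin\N$ and $f$ vanishes near $S$, then the function \eqref{Q} belongs to $\cA^\alpha$.
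\end{lemma}

\begin{proof}
The argument is the usual one for cylindrical ends, cf.\ \cite{M}. Let $u=P^{-1}f$, and put $\beta=\alpha$ in cases ii) and iii).

{\it Step i)} By elliptic regularity $u\in C^\infty(X\setminus S)$. Since $u\in L^2(d\rho\,dy)$ in the collar and $f\in\cA^{-1/2}$, interior estimates give $u\in\cA^{-1/2}$.

{\it Step ii)} We remove the Taylor polynomial of $f$. For $Y\in C^\infty(S)$ and an integer $0\le k<\beta$, the function $P(\rho^kY)$ is smooth and equals
\[
\rho^k\big(A-k(k+1)\big)Y+O(\rho^{k+1}).
\]
The operator $A-k(k+1)$ is invertible unless $k=h-1$. This exception occurs only for $h\in\N$ and $\beta=\alpha$, and then $k$ is the largest integer below $\beta$. In that case the operator is invertible on $\bM^\perp$, while near $S$
\[
P(\rho^{h-1}\log\rho\;Y)=-(2h-1)\rho^{h-1}Y\mod\cA^\alpha,\qquad Y\in\bM .
\]
We proceed by induction on $k$. After subtracting from $u$ a polynomial in $\rho$ multiplied by $\zeta$, and in the exceptional case a term $\zeta eY$, we may assume that $f\in\cA^\beta$. Nothing is subtracted if $f$ vanishes near $S$.

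{\it Step iii)} If $u\in\cA^b$, then $P_0(\zeta u)\in\cA^{\min(\beta,b+1)}$ by \eqref{pert}. In case i), finitely many applications of Lemma \ref{lP0} give $u\in\cA^\beta$. In cases ii) and iii), they give $u\in\cA^b$ for all $b<h-1$, including $b=\alpha-1$. One more application yields $u-\zeta\rho^{h-1}Y\in\cA^\alpha$ with $Y\in\bM$. The function $\rho^{h-1}$ is smooth if $h\in\N$, and is a multiple of $e$ otherwise.

Uniqueness holds because $\zeta eY\notin\cC^\alpha$ for $Y\neq0$. Continuity follows from the closed graph theorem.
\end{proof}

\begin{defin}
For a solution $\phi$ of \eqref{L} we set
\begin{equation}\label{I}
I[\phi]=\cQ\big(c\,\dot\phi(0)-\cB\phi(0)\big)\in\bM .
\end{equation}
\end{defin}

Formally, $P^{-1}(c\dot\phi(0)-\cB\phi(0))=\int_0^\infty\phi\,dv$. Note that $\cQ Pw=0$ for $w\in C_0^\infty(X)$. In particular,
\begin{equation}\label{Idot}
I[\dot\phi]=-\cQ P\phi(0)=0 .
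\end{equation}
For $h\in\N$, Step ii) shows that $I[\phi]$ depends only on finitely many derivatives of the data on $S$, like the conserved quantities of \cite{A11,LMRT}. For $h\notin\N$ it is nonlocal, by Proposition \ref{gen} ii) below.

\begin{lemma}\label{lPhi}
Let $\Phi_Y=\theta\zeta WY$ with $Y\in\bM$, and let $F=\cL\Phi_Y$. Then for all $i,k\geq0$ and every differential operator $Q$ on $S$,
\begin{equation}\label{Fb}
|\pa_v^i\pa_\rho^kQF|\le Cv^{k-h-1-i}(1+v\rho)^{-k},\qquad v\ge1 .
\end{equation}
Moreover, $F(v)=O(v^{\delta-2})$ in $\cF^\alpha$, and $\int\cQ F(v)\,dv=Y$.
\end{lemma}

\begin{proof}
By \eqref{pert} and Lemma \ref{lW} i), for $v\ge2$ the function $F$ is a finite sum of terms $\rho D^lW$, $D^l\dot W$ and $\ddot W$, with smooth coefficients supported in the collar. Hence \eqref{Fb} follows from \eqref{Wb}, since $h>1$ and $\rho\le(1+v\rho)/v\le2$.

For $i=0$, the right side of \eqref{Fb} is at most $Cv^{\alpha-h-1}$ if $k<\alpha$, and at most $Cv^{\alpha-h-1}\rho^{\alpha-k}$ if $k>\alpha$. This is the bound in $\cF^\alpha$.

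Finally, $\int F\,dv=P\int\Phi_Y\,dv$ on $X\setminus S$. By Lemma \ref{lW} iii), $\int\Phi_Y\,dv-\zeta eY\in C_0^\infty(X)$. Thus $\cQ\int F\,dv=Y$.
\end{proof}

\begin{pro}\label{gen}
i) The map $(\phi(0),\dot\phi(0))\mapsto I[\phi]$ is linear, continuous and onto $\bM$. Thus $I[\phi]\ne0$ outside a closed subspace of codimension $\dim\bM\ge1$.\\
ii) Let $h\notin\N$ and $\phi(0)=0$. If $\dot\phi(0)\in C_0^\infty(X\setminus S)$ is nonnegative and not identically zero, then $I[\phi]\neq0$.
\end{pro}

\begin{proof}
i) In Lemma \ref{lPhi} we have $F(v)\in C_0^\infty(X)$ for each $v$. So every $Y\in\bM$ lies in the finite-dimensional space $\cQ\,C_0^\infty(X)$. Every $f\in C_0^\infty(X)$ occurs in \eqref{I}, for the data $(0,f/c)$. Continuity follows from Lemma \ref{lP}.

ii) Let $u=P^{-1}(c\dot\phi(0))$. Testing the equation with the negative part of $u$ gives $u\ge0$. Then $u>0$ on $X\setminus S$ by the strong maximum principle. By Lemma \ref{lP} iii),
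\begin{equation}\label{upos}
u=e(\rho)I[\phi]+O(\rho^\alpha),\qquad\rho\to0 .
\end{equation}
Choose a component $S_1$ of $S$ and $Y\in\bM$ with $Y>0$ on $S_1$. Put $w=(\rho^{h-1}+\rho^{h-1/2})Y$. For small $\rho_1$,
\[
Pw=-(h-\tfrac14)\rho^{h-1/2}Y+O(\rho^h)\le0\qquad\text{on }(0,\rho_1]\times S_1 .
\]
Take $t>0$ such that $u\ge tw$ on $\{\rho_1\}\times S_1$. Both functions tend to zero as $\rho\to0$, so $u\ge tw$ on $(0,\rho_1]\times S_1$ by the maximum principle. Since $\alpha>h-1$, \eqref{upos} forces $I[\phi]\neq0$.
\end{proof}

\subsection{Energy flux and horizon equations}

\begin{lemma}\label{lE}
Let $w\in C^\infty(\R\times X)\cap C^\infty(\R;\cE)$ vanish for $v\le0$. Then
\begin{equation}\label{flux}
\|\gamma_0\dot w\|_{L^2(\R\times S)}\le C\int\|\pa_v\cL w\|_{\cE^*}\,dv .
\end{equation}
\end{lemma}

\begin{proof}
For $u\in C_0^\infty(X)$ we have $u\cB u=\dv(u^2B)$, hence $\langle\cB u,u\rangle=-\int_Su^2dy$. This extends to $u\in C^\infty(X)\cap\cE$ by approximating $(1-\zeta)u$ and using \eqref{far}. Therefore
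\begin{equation}\label{en}
\frac12\frac d{dv}\Big(\int c\,\dot w^2d\mu+\|w\|_\cE^2\Big)+\int_S\dot w^2dy=\langle\cL w,\dot w\rangle .
\end{equation}
Let $b$ be the integral in \eqref{flux}, and let $m_T=\sup_{v\le T}\|w(v)\|_\cE$. Integration by parts in $v$ gives $|\int_0^T\langle\cL w,\dot w\rangle dv|\le2b\,m_T$. Then \eqref{en} implies $m_T\le4b$, and the flux up to time $T$ is at most $8b^2$.
\end{proof}

For a b-operator $Q$, the trace $\gamma_kQw$ involves only $\gamma_0w,\dots,\gamma_kw$. So \eqref{pert} gives, for every smooth $w$,
\begin{equation}\label{hier}
2\,\pa_v\gamma_{k+1}w=\sum_{j\le k}\ \sum_{i\le2}Q_{kji}\,\pa_v^i\gamma_jw-\gamma_k\cL w,
\end{equation}
where the $Q_{kji}$ are differential operators on $S$ of order at most two. We apply $\pa_v^{k+1}$ to \eqref{hier} and use induction on $k$. The result is
\begin{equation}\label{hier2}
\pa_v^{k+1}\gamma_kw=\sum_{i\ge1}Q'_{ki}\,\pa_v^i\gamma_0w+\sum_{l<k}\ \sum_{i\ge l+1}Q''_{kli}\,\pa_v^i\gamma_l\cL w .
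\end{equation}
The sums are finite, and the operators $Q',Q''$ on $S$ have order at most $2k$.

\subsection{Time asymptotics}

We now state the main theorem.

\begin{theorem}\label{main}
Assume C1--C3. Let $\phi$ solve \eqref{L} with initial data in $C_0^\infty(X)$, and let $\delta$ be as in \eqref{alpha}. Define $r_k$ by
\begin{equation}\label{asym}
\gamma_k\phi(v)=\Big(-\frac12\Big)^k\frac{\Gamma(h+k)}{\Gamma(h)}\,I[\phi]\,v^{k-h}+r_k(v).
\end{equation}
Then, as $v\to\infty$,\\
i) $\|r_k(v)\|_{H^{-2k}(S)}\to0$ for $0\le k\le h$;\\
ii) $\|r_k(v)\|_{H^s(S)}=O(v^{k-h-\delta/2})$ for $k>h$ and every $s$.
\end{theorem}

\begin{proof}
{\it Step i)} Put $\psi=\theta\phi-\Phi_{I[\phi]}$ and $F=\cL\psi$. Then $r_k=\gamma_k\psi$ for $v\ge2$. Since $\cL(\theta\phi)\in C_0^\infty(\R\times X)$, Lemma \ref{lPhi} shows that $F$ satisfies \eqref{Fb} and that $F(v)=O(v^{\delta-2})$ in $\cF^\alpha$. Further,
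\[
\int\cL(\theta\phi)\,dv=-\int_0^\infty\cL\big((1-\theta)\phi\big)\,dv
=c\,\dot\phi(0)-\cB\phi(0)-P\int_0^\infty(1-\theta)\phi\,dv ,
\]
and the last integral belongs to $C_0^\infty(X)$. So $q(v)=\cQ F(v)$ satisfies
\begin{equation}\label{q}
\int q(v)\,dv=I[\phi]-I[\phi]=0,\qquad |q(v)|\le Cv^{\delta-2}.
\end{equation}

Fix a nonnegative $\eta\in C_0^\infty(0,1)$ with integral one, and let $\eta_\ve(v)=\ve\eta(\ve v)$ for $0<\ve\le1/2$. In Steps ii) and iii) we prove that
\begin{equation}\label{low}
\|\eta_\ve*\pa_v^{k+1}\gamma_k\psi\|_{L^2(\R;H^{-2k}(S))}\le C\ve^{3/2}(\ve^k+\ve^\alpha),\qquad 0\le k\le h .
\end{equation}

The following notation is convenient. Let $Z$ be a Fr\'echet space, and let $w\in C^\infty(\R;Z)$ depend on $\ve$ and vanish for $v\le0$. We write $w=\cO(\ve^a;Z)$ if
\[
\int p(\pa_v^iw)\,dv\le C_{p,i}\,\ve^{a+i}
\]
for every continuous seminorm $p$ on $Z$ and every $i\ge0$. In this case $\sup_vp(\pa_v^iw)\le C\ve^{a+i+1}$, and hence
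\begin{equation}\label{L2}
\|p(\pa_v^iw)\|_{L^2(\R)}\le C\ve^{a+i+1/2}.
\end{equation}

{\it Step ii)} We construct the Born series. Let $J\ge0$ be the integer with $|\alpha-J|<1/2$, and put $\zeta_\ve=\zeta(\rho/\ve)$. For noninteger $\beta>-1/2$ define
\[
T_\beta u=u-\zeta_\ve(u-\pi_\beta u).
\]
Uniformly in $\ve$, the operator $T_\beta$ is bounded in $\cU^\beta$, and $1-T_\beta$ is bounded from $\cU^\beta$ to $\cA^\beta$. The function $T_\beta u$ equals $u$ outside the layer $\rho\le\ve$, and it equals $\pi_\beta u$ for $\rho\le\ve/2$. In particular it is smooth on $X$.

Let $F_0=\eta_\ve*F=\cO(1;\cF^\alpha)$. By Lemma \ref{lP} ii),
\[
P^{-1}F_0=w+\zeta e\,(\eta_\ve*q),\qquad w=\cO(1;\cU^\alpha).
\]
By \eqref{q} and the inequality $\delta<1/2$,
\[
\|\pa_v^i\eta_\ve*q\|_{L^1}\le C\ve^i\int_1^\infty\min(1,\ve v)\,|q(v)|\,dv\le C\ve^{i+1/2}.
\]
Also $\ve^{1/2}(1-\zeta_\ve)\zeta e$ is bounded in $\cU^\alpha$, again because $\delta<1/2$. Therefore
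\[
u_0:=T_\alpha w+(1-\zeta_\ve)\zeta e\,(\eta_\ve*q)=\cO(1;\cU^\alpha).
\]
Now define recursively
\[
F_j=(\cB\pa_v-c\,\pa_v^2)u_{j-1}\quad(1\le j\le J+1),\qquad
u_j=T_{\alpha-j}P^{-1}F_j\quad(1\le j\le J).
\]
For $1\le j\le J$ we have $-1/2<\alpha-j<h-1$. Hence \eqref{loss} and Lemma \ref{lP} i) give
\begin{equation}\label{uj}
F_j=\cO(\ve^j;\cF^{\alpha-j}),\qquad u_j=\cO(\ve^j;\cU^{\alpha-j}),\qquad0\le j\le J .
\end{equation}
For $\rho\le\ve/2$, the function $u_j$ is a polynomial in $\rho$ of degree less than $\alpha-j$. So $u_j$ is smooth on $\R\times X$, and
\begin{equation}\label{tru}
\gamma_lu_j=\cO(\ve^j;C^\infty(S))\qquad\text{for all }l\ge0 .
\end{equation}
Put $E_j=F_j-Pu_j$. This function is supported in $\rho\le\ve$, and $\cL u_j=F_j-E_j-F_{j+1}$. Thus the remainder $z=\eta_\ve*\psi-\sum_{j=0}^Ju_j$ satisfies
\[
\cL z=R:=E_0+\dots+E_J+F_{J+1}.
\]

{\it Step iii)} We estimate the source $R$.

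\begin{lemma}\label{lR}
We have $R=\cO(\ve^{\alpha+1/2};\cE^*)$. For integers $0\le l<\alpha$ we have $\gamma_lR=\cO(\ve^{\alpha-l};L^2(S))$.
\end{lemma}

\begin{proof}
By \eqref{uj}, $E_0=\cO(1;\cC^\alpha)$. For $N=\lceil\alpha\rceil$, this bounds $\pa_\rho^NE_0$ by a multiple of the integrable function $\rho^{\alpha-N}$. We integrate from $\rho=\ve$, where $E_0$ vanishes to infinite order, and obtain
\[
\pa_\rho^lE_0=\cO(\ve^{\alpha-l};L^\infty),\qquad l<\alpha .
\]
Since $E_0$ is supported in $\rho\le\ve$, both bounds for $E_0$ follow.

For $1\le j\le J$,
\[
E_j=P(1-T_{\alpha-j})P^{-1}F_j=\cO(\ve^j;\cA^{\alpha-j}).
\]
As $\alpha-j>-1/2$, integration over $\rho\le\ve$ gives $E_j=\cO(\ve^{\alpha+1/2};L^2)$. The trace $\gamma_lE_j$ vanishes if $l<\alpha-j$. Otherwise $j>\alpha-l$, and $\gamma_lE_j=\cO(\ve^j;L^2(S))$ by \eqref{tru}.

Finally, $u_J$ does not depend on $\rho$ for $\rho\le\ve/2$. Since $\alpha-J<1/2$, \eqref{uj} gives $\zeta\pa_\rho u_J=\cO(\ve^{\alpha-1/2};L^2)$. The other terms of $\cB u_J$, and also $cu_J$, are $\cO(\ve^J;\cE^*)$, and $J>\alpha-1/2$. Hence $F_{J+1}=\cO(\ve^{\alpha+1/2};\cE^*)$. Its traces are $\cO(\ve^{J+1};L^2(S))$ by \eqref{tru}, and $J+1>\alpha$.
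\end{proof}

Lemma \ref{lE}, applied to $\pa_v^{i-1}z$, now yields
\[
\|\pa_v^i\gamma_0z\|_{L^2(\R\times S)}\le C\ve^{\alpha+3/2},\qquad i\ge1 .
\]
If $l<k\le h$, then $l<\alpha$. So Lemma \ref{lR} and \eqref{L2} give the same bound for $\pa_v^i\gamma_lR$ with $i\ge l+1$. By \eqref{hier2},
\[
\|\pa_v^{k+1}\gamma_kz\|_{L^2(\R;H^{-2k}(S))}\le C\ve^{\alpha+3/2}.
\]
By \eqref{tru} and \eqref{L2}, the corresponding norms of the $u_j$ are $O(\ve^{k+3/2})$. This proves \eqref{low}.

{\it Step iv)} Let $n=\lfloor h\rfloor$ and $\kappa=h+\delta-n$. Then $0<\kappa<1$, and for $k\le n$ the right side of \eqref{low} is $O(\ve^{k+1/2+\kappa})$.

Lemma \ref{lE} and \eqref{Fb} show that $\pa_v^i\gamma_0\psi\in L^2(\R\times S)$ for $i\ge1$. By \eqref{Fb}, also $\pa_v^i\gamma_lF\in L^2(\R\times S)$ for $i\ge l+1$. Hence \eqref{hier2} gives $\pa_v^i\gamma_k\psi\in L^2(\R;H^{-2k}(S))$ for all $i\ge k+1$.

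So Lemma \ref{lF} applies to $\gamma_k\psi$. For $k\le n$ and all $i\ge0$ we get
\begin{equation}\label{small}
\pa_v^i\gamma_k\psi(v)\to0,\qquad\int_0^v\gamma_k\psi(s)\,ds=O(v^{1-\kappa})\qquad\text{in }H^{-2k}(S).
\end{equation}
This proves assertion i).

{\it Step v)} We claim that for $k>n$ and all $i\ge0$,
\begin{equation}\label{big}
\|\pa_v^i\gamma_k\psi(v)\|_{H^{-2k}(S)}=O(v^{k-h-\delta}).
\end{equation}
Take \eqref{hier} with $k=n$ and $w=\psi$. By \eqref{small} and \eqref{Fb}, its right side is bounded together with all its $v$-derivatives, and its integral over $[0,v]$ is $O(v^{1-\kappa})$. This is \eqref{big} for $k=n+1$. If \eqref{big} holds up to some $k>n$, then the right side of \eqref{hier} and its $v$-derivatives are $O(v^{k-h-\delta})$. Integration gives \eqref{big} for $k+1$.

On the other hand, Proposition \ref{tang} gives $\|r_k(v)\|_{H^l(S)}=O(v^{k+1})$ for every $l$. We use the interpolation inequality
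\[
\|r_k\|_{H^s}\le C\|r_k\|_{H^{-2k}}^{1-t}\|r_k\|_{H^l}^{t},\qquad t=\frac{s+2k}{l+2k},\qquad 0\le s\le l .
\]
Taking $l$ large, we obtain assertion ii).
\end{proof}

\section{Application to extremal black holes}\label{app}

We first restate the hypotheses in terms of the metric.

\begin{theorem}\label{geo}
Let $g$ be a smooth Lorentzian metric on $\R\times X$, independent of $v$, with spacelike slices $v=\mathrm{const}$. Assume the following.\\
a) $g(\pa_v,\pa_v)<0$ on $X\setminus S$, and it is bounded away from zero outside a compact set. Causal futures of compact sets have relatively compact intersection with each $\{v\le T\}$.\\
b) The pullbacks of $g$ under $(v,\rho,y)\mapsto(v/\ve,\ve\rho,y)$ converge pointwise, as $\ve\to0$, to
\[
\sigma(y)\,(-\rho^2dv^2+2\,dv\,d\rho)+g_S,
\]
where $\sigma>0$ and $g_S$ is a Riemannian metric on $S$.

Then Theorem \ref{main} and Proposition \ref{gen} hold for \eqref{KG} with any $m>0$, and
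\[
A=-\dv_{g_S}(\sigma\nabla_{g_S})+m^2\sigma .
\]
\end{theorem}

\begin{proof}
Choose $d\mu$ equal to $d\rho\,d\mathrm{vol}_{g_S}$ in the collar, and write $d\mathrm{vol}_g=\Omega\,dv\,d\mu$. Then $\cL=\Omega(m^2-\Box_g)$ has the form \eqref{L}, with
\[
\Omega g^{-1}=-c\,\pa_v^2+2B\,\pa_v+G,\qquad U=m^2\Omega .
\]
We have $c>0$ because the slices are spacelike, and $G>0$ where $\pa_v$ is timelike. This is C1. Condition C3 follows from a), since
\[
g(\pa_v,\pa_v)=-\frac{\Omega}{c+G^{-1}(B,B)} .
\]
By b), $\Omega|_S=\sigma$, and the pullbacks of $\Omega g^{-1}$ converge to $2\pa_v\pa_\rho+D\otimes D+\sigma g_S^{-1}$. By Taylor's formula,
\[
B^\rho=1+O(\rho),\quad G^{\rho\rho}=\rho^2+O(\rho^3),\quad G^{\rho y}=O(\rho^2),\quad G^{yy}=\sigma g_S^{-1}+O(\rho).
\]
This is C2.
\end{proof}

An example without spatial symmetry is the Majumdar--Papapetrou metric \cite{HH},
\[
g=-H^{-2}dt^2+H^2dx^2,\qquad H=1+\sum_{j=1}^N\frac{M_j}{|x-x_j|},\qquad x\in\R^3 .
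\]
In polar coordinates $(r,y)$ centered at $x_j$ we have $H^2=M_j^2r^{-2}+b_jr^{-1}+f_j(r,y)$, with $b_j$ constant and $f_j$ smooth. Put
\[
\tau=-\frac{M_j^2}r+b_j\log r+\int_0^rf_j\,dr,\qquad V=t+\tau,\qquad\omega=dV-d_y\tau .
\]
Then $g=-H^{-2}\omega^2+2\,\omega\,dr+(rH)^2g_{\mathbb S^2}$ is smooth up to $r=0$, and $d(V-r)$ is timelike for small $r$.

Take a smooth function $f$ such that $0\le f'\le1$, $f'=1$ near $-\infty$, and $f=0$ on $[-C,\infty)$ with a large $C$. Set $v=t+f(\tau-r)$ near each $x_j$, and $v=t$ elsewhere. Then $dv$ is timelike, being a convex combination of $dt$ and $d(V-r)$. Conditions a) and b) hold with $\rho=r/M_j^2$ and $\sigma=M_j^2$. Hence \eqref{asym} holds with
\[
h=\tfrac12+\sqrt{\tfrac14+m^2\min\nolimits_jM_j^2}.
\]
The coefficient $I[\phi]$ is constant on each horizon, and it is generically nonzero on every horizon of least mass.

Next we consider the extremal Kerr--Newman black hole with mass $M$ and rotation parameter $|a|\le M$, in ingoing coordinates $(V,r,\vartheta,\varphi)$. The cases $a=0$ and $|a|=M$ are extremal Reissner--Nordstr\"om and extremal Kerr. Let $v=V-(r-M)$ and
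\[
A=-\Delta_{\mathbb S^2}+m^2(M^2+a^2\cos^2\vartheta).
\]

\begin{theorem}\label{KN}
Let $\phi$ solve \eqref{KG} with smooth compactly supported data on $\{v=0,\ r\ge M\}$. If $a\neq0$, assume that $\phi$ is axisymmetric. Let $\pa_r$ be taken at fixed $V$.\\
i) Uniformly on $\mathbb S^2$, as $V\to\infty$,
\[
\pa_r^k\phi|_{r=M}=\frac{(-1)^k\,\Gamma(h+k)}{2^k(M^2+a^2)^k\,\Gamma(h)}\,I[\phi]\,V^{k-h}+
\begin{cases}o(1),&k\le h,\\ O(V^{k-h-\delta/2}),&k>h.\end{cases}
\]
The function $I[\phi]$ is a multiple of the positive ground state of $A$. It vanishes only for data in a closed hyperplane.\\
ii) Let $a=0$ and $\phi=\chi(v,r)Y_l$, where $Y_l$ is a spherical harmonic of degree $l$. Then i) holds for $\chi$, with a constant $I$ and with
\[
h=\tfrac12+\sqrt{(l+\tfrac12)^2+m^2M^2}.
\]
\end{theorem}

\begin{proof}
Put $\Sigma=r^2+a^2\cos^2\vartheta$. On the functions considered,
\[
\Sigma\,\Box_g=\pa_r(r-M)^2\pa_r+2(r^2+a^2)\pa_V\pa_r+2r\pa_V+a^2\sin^2\vartheta\,\pa_V^2+\Delta_{\mathbb S^2}.
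\]
In the variables $(v,r)$, the equation becomes \eqref{L} on $X=[M,\infty)\times\mathbb S^2$, with
\[
c=\Sigma+b,\qquad B=b\,\pa_r,\qquad G=(r-M)^2\pa_r\otimes\pa_r+g_{\mathbb S^2}^{-1},\qquad U=m^2\Sigma,
\]
where $b=2Mr-M^2+a^2$. Conditions C1--C3 hold with $\rho=(r-M)/(M^2+a^2)$ and $d\mu=d\rho\,d\mathrm{vol}_{\mathbb S^2}$. So Theorem \ref{main} applies.

Passing from fixed $v$ to fixed $V$ replaces $\pa_r$ by $\pa_r-\pa_v$. By \eqref{Idot} and Theorem \ref{main}, the additional terms belong to the remainder. The space $\bM$ is one-dimensional, and averaging the data over rotations that preserve $\cL$ does not change $I[\phi]$. Hence Proposition \ref{gen} i) remains true in the class of symmetric data.

It remains to prove uniform convergence for $k\le h$. The Carter operator
\[
K=\Delta_{\mathbb S^2}+a^2\sin^2\vartheta\,\pa_v^2-m^2a^2\cos^2\vartheta
\]
commutes with $\cL$. Suppose that $\gamma_k\phi(v)$ is bounded in $H^s$ for every solution, as is the case for $s=-2k$. Applying this to $\phi$, $\ddot\phi$ and $K\phi$, we see that $\Delta_{\mathbb S^2}\gamma_k\phi(v)$ is bounded in $H^s$. By induction, $\gamma_k\phi(v)$ is bounded in all Sobolev norms. Interpolation with Theorem \ref{main} i) completes the proof of i).

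In case ii), $\chi$ is a spherically symmetric solution of the same equation with $U$ replaced by $U+l(l+1)$. The argument above applies to this equation.
\end{proof}

\begin{remark}
i) On a component of $S$ where the lowest eigenvalue of $A$ exceeds $h(h-1)$, the coefficient $I[\phi]$ vanishes. There Theorem \ref{main} gives only an upper bound.\\
ii) For $k<h$ we prove decay without a rate. In view of the oscillating tails, the explicit term in \eqref{asym} is not expected to dominate for small $k$.\\
iii) Non-axisymmetric fields with $a\ne0$ are not covered, since their conserved energy is not positive.
\end{remark}

\appendix

\section{Appendix: Tangential derivatives on the horizon}

We need a bound whose power of $v$ does not depend on the number of tangential derivatives.

\begin{pro}\label{tang}
Under the assumptions of Theorem \ref{main}, for all $i,k,l\ge0$,
\[
\|\pa_v^i\gamma_k\phi(v)\|_{H^l(S)}\le C_{ikl}\,v^{k+1},\qquad v\ge1 .
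\]
\end{pro}

The proof uses a multiplier of the type introduced in \cite{DR} at null infinity, and used in \cite{A11,AAG} at a degenerate horizon. Put $|w|_b^2=|Dw|^2+G_S(dw,dw)+Uw^2$ and
\[
N(w)^2=\int_0^T\Big[\int\big(\rho^{-1/2}\dot w^2+|w|_b^2\big)\,d\mu+\int_S\dot w^2dy\Big]dv .
\]
Let $\|\cdot\|$ denote the norm of $L^2([0,T]\times X)$.

\begin{lemma}\label{lM}
There are $\rho_0>0$ and $C$, independent of $T$, such that $N(w)\le C\|\cL w\|$ for all smooth $w$ supported in $\{v\ge0,\ \rho\le\rho_0\}$.
\end{lemma}

\begin{proof}
Let $a=1+\rho^{1/2}$ and $B_1=B-\pa_\rho$. Below, $\equiv$ means equality up to an integral of $O(\dot w^2+|\dot w|\,|w|_b+\rho|w|_b^2)$. Integration by parts with a b-field gives no boundary term. We find
\begin{align*}
\int(c\ddot w+Pw)\,a\dot w\,d\mu&\equiv\frac d{dv}\int\frac a2\big(c\dot w^2+G(dw,dw)+Uw^2\big)d\mu,\\
-\int(\cB\dot w)\,a\dot w\,d\mu&\equiv\int_S\dot w^2dy+\frac12\int\rho^{-1/2}\dot w^2d\mu,\\
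-\int(c\ddot w-\cB\dot w)\,Dw\,d\mu&\equiv\frac d{dv}\int\big(\rho|\pa_\rho w|^2+(B_1w-c\dot w)Dw\big)d\mu,\\
-\int Pw\,Dw\,d\mu&\equiv\frac12\int|w|_b^2\,d\mu .
\end{align*}
In the third line we used that $[D,B_1]$ is a b-field. In the fourth we used $-\int Df\,d\rho=\int f\,d\rho$.

Since $|Dw|^2=\rho\cdot\rho|\pa_\rho w|^2$, the sum of the two densities under $d/dv$ is nonnegative for small $\rho_0$. We add the four relations and integrate over $[0,T]$. For small $\rho_0$ the error terms are at most $N(w)^2/4$. Hence
\[
\tfrac14N(w)^2\le\|\cL w\|\,\|a\dot w-Dw\|\le C\|\cL w\|\,N(w).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{tang}]
{\it Step i)} By the energy identity \eqref{en}, each $\pa_v^i\phi(v)$ is bounded in $\cE$ for $v\geq0$. We apply elliptic regularity repeatedly to $P\phi=\cB\dot\phi-c\ddot\phi$ and its $v$-derivatives. It follows that all derivatives of $\phi$ are bounded on $[0,\infty)\times X'$ for every compact $X'\subset X\setminus S$.

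{\it Step ii)} Let $\Lambda=A^{1/2}$. This is an invertible elliptic pseudodifferential operator of order one on $S$, and it commutes with $\cL_0$. Put $b=\rho^2/G(d\rho,d\rho)=1+O(\rho)$. Then
\[
b\cL=\cL_0+\rho P_2+Q\pa_v+bc\,\pa_v^2,
\]
where $Q$ is a b-operator of order one, and $P_2$ is a b-operator of order two \emph{without a $D^2$ term}.

Let $\Psi^j$ stand for any family of pseudodifferential operators of order $j$ on $S$ that is smooth in $\rho$. For $l\ge1$,
\[
[b\cL,\Lambda^l]=\rho(\Psi^lD+\Psi^{l+1})+(\Psi^{l-1}D+\Psi^l)\pa_v+\Psi^{l-1}\pa_v^2 .
\]
For $w$ supported in $\{v\ge0,\ \rho\le\rho_1\}$ with $\rho_1\le\rho_0$, Lemma \ref{lM} therefore gives
\begin{equation}\label{comm}
N(\Lambda^lw)\le C_l\big(\|\Lambda^lb\cL w\|+\rho_1N(\Lambda^lw)+N(\Lambda^{l-1}\dot w)\big),
\end{equation}
with $C_l$ independent of $\rho_1$ and $T$.

{\it Step iii)} Fix $l_0$, and choose $\rho_1$ so that $C_l\rho_1\le1/2$ for $l\le l_0$. Take $w=\pa_v^i\big(\theta\,\zeta(\rho/\rho_1)\phi\big)$. By Step i), $\cL w$ is bounded together with all its derivatives. By Lemma \ref{lM}, \eqref{comm} and induction on $l$,
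\[
N(\Lambda^lw)\le CT^{1/2}\qquad\text{for all }i\text{ and all }l\le l_0 .
\]
The boundary term in $N$ and the Cauchy--Schwarz inequality now give $\|\pa_v^i\gamma_0\phi(T)\|_{H^l}\le CT$ for $T\ge2$. This is the case $k=0$. The general case follows by induction on $k$, integrating \eqref{hier} with $w=\phi$.
\end{proof}

\section{Appendix: A lemma on Fourier integrals}

Let $\mathbf H$ be a Hilbert space, and let $\eta_\ve$ be as in the proof of Theorem \ref{main}.

\begin{lemma}\label{lF}
Let $k\ge0$ be an integer and $0<\kappa<1$. Suppose that $f\in C^\infty(\R;\mathbf H)$ vanishes for $v\le0$, that $f^{(i)}\in L^2(\R;\mathbf H)$ for all $i\ge k+1$, and that
\[
\|\eta_\ve*f^{(k+1)}\|_{L^2}\le C\ve^{k+1/2+\kappa},\qquad0<\ve\le1/2 .
\]
Then, as $v\to\infty$, we have $f^{(i)}(v)\to0$ for every $i\ge0$, and $\int_0^vf(s)\,ds=O(v^{1-\kappa})$.
\end{lemma}

\begin{proof}
Let $p(\omega)$ be the Fourier transform of $f^{(k+1)}$ divided by $(\mathrm i\omega)^{k+1}$. For $|\omega|\le\ve$ we have $|\hat\eta_\ve(\omega)|\ge\cos1$. So the Plancherel theorem and the Cauchy--Schwarz inequality give
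\begin{equation}\label{dy}
\int_{\ve/2\le|\omega|\le\ve}\|p(\omega)\|\,d\omega\le C\ve^\kappa .
\end{equation}
For $|\omega|\ge1/2$ we use the square integrability of the higher derivatives. Altogether, $\omega^ip\in L^1(\R;\mathbf H)$ for every $i\ge0$.

By the Riemann--Lebesgue lemma, the inverse Fourier transform $\tilde f$ of $p$ tends to zero at $\pm\infty$ with all its derivatives. The difference $f-\tilde f$ has zero derivative of order $k+1$, so it is a polynomial. It tends to zero at $-\infty$, hence $f=\tilde f$.

Finally, for $v\ge1$, \eqref{dy} implies
\[
\Big\|\int_0^vf(s)\,ds\Big\|\le C\int\min(v,|\omega|^{-1})\,\|p(\omega)\|\,d\omega
\le C+C\sum_{j\ge1}\min(v,2^j)\,2^{-j\kappa}\le Cv^{1-\kappa}.\qedhere
\]
\end{proof}

\end{document}
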